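\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{The ergodic theorem for random walk averages at the $L^{1}$ endpoint via local large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random walk attracted to a stable law, or more generally in Feller's class, is shown to satisfy the pointwise ergodic theorem in $L^{1}$ if and only if its angular ratio is bounded. This answers the endpoint question of Bellow, Jones and Rosenblatt for these walks. For arbitrary walks we come within an iterated logarithm of $L^{1}$. In doing so we show that the sharp integrability condition in the Stein--Rota theorem on self-adjoint Markov operators is $L\log\log L$, and that this can replace $L\log L$ in Bufetov's ergodic theorem for free groups.
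\end{abstract}

\section{Introduction}

Averaging a function along the orbit of a measure preserving map, with the weights $\Prob(S_{n}=x)$ of a random walk, leads to an ergodic theorem whose $L^{p}$ theory is complete for $p>1$. By \cite{BJR} and \cite{Los}, almost everywhere convergence holds exactly when the walk has bounded angular ratio. Whether this condition suffices in $L^{1}$ was left open in \cite{BJR}, and the positive answers known to us require either a finite variance or some local regularity of the step distribution. Hypotheses of the same kind used to be imposed in renewal theory. Doney \cite{D} removed them by means of a local large deviation bound, obtained by truncating the steps and tilting what remains, after which the large steps can be handled separately. We carry this idea over to ergodic theory. Our first result is a local large deviation bound which is uniform on dyadic blocks of time and also controls differences. It gives a complete answer to the $L^{1}$ question in Feller's class, and hence in every stable domain of attraction.

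Outside that class we do not reach $L^{1}$, but we miss it only by an iterated logarithm. This part rests on a separate estimate, for a renewal sum, which holds for general Markov operators. It settles a second problem, that of finding the right integrability condition in the theorem of Stein \cite{St} and Rota \cite{R}. There $L\log L$ was known to be enough and $L^{1}$ not to be \cite{O}.

\section{Results}

Let $S_{n}=X_{1}+\cdots+X_{n}$ be a random walk on $\Z$ whose steps are copies of $X$, with mass function $p$ and characteristic function $\phi$. Write $p_{n}(x)=\Prob(S_{n}=x)$ and $\nabla g(x)=g(x+1)-g(x)$. We always assume strict aperiodicity, that is $|\phi(t)|<1$ for $0<|t|\leq\pi$. For $r>0$ put
\begin{gather*}
G(r)=\Prob(|X|>r),\qquad K(r)=r^{-2}\E(X^{2}:|X|\leq r),\\
M(r)=r^{-1}\E(X:|X|\leq r),\qquad Q(r)=G(r)+K(r)=\E\min(1,X^{2}/r^{2}).
\end{gather*}
The walk is in \emph{Feller's class} if
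\begin{equation}
\limsup_{r\rightarrow\infty}G(r)/K(r)<\infty, \label{F}
\end{equation}
and we call it \emph{centred} if
\begin{equation}
\limsup_{r\rightarrow\infty}|M(r)|/Q(r)<\infty. \label{C}
\end{equation}
For large $N$ define $a_{N}$ by $Q(a_{N})=1/N$. Let $Z_{N}$ be a compound Poisson variable with L\'{e}vy measure $4Np(x)\one_{(|x|>a_{N})}$, and set
\[
h_{N}(x)=a_{N}^{-1}\,\E\exp(-|x-Z_{N}|/a_{N}).
\]
The letters $c$ and $C$ stand for positive constants, which depend only on the walk or operator under discussion and need not be the same at each occurrence.

\begin{theorem}
\label{LLD}Assume (\ref{F}) and (\ref{C}). There is an $N_{0}$ such that for $N\geq N_{0}$ and $x\in\Z$
\begin{equation}
\max_{N\leq n\leq 2N}\left\{p_{n}(x)+a_{N}|\nabla p_{n}(x)|\right\}\leq Ch_{N}(x). \label{l1}
\end{equation}
Moreover
\begin{equation}
\sum_{x}h_{N}(x)\leq C,\qquad\sum_{|x|>R}h_{N}(x)\leq CNQ(R)\quad\text{for }R\geq a_{N}. \label{l2}
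\end{equation}
\end{theorem}

\begin{remark}
The proof also shows that $h_{N}(x)\leq CNQ(|x|)/a_{N}$ for $|x|\geq a_{N}$, which is a bound of the type found in \cite{D}, \cite{CD} and \cite{Ber}. That bound is not summable in $x$ when the stable index is less than $1$, and this is why we keep the law of the large steps inside $h_{N}$. Kernels of stable processes are estimated in a similar way in \cite{BS}. Local limit theorems in Feller's class go back to \cite{GJP}.
\end{remark}

Now let $\tau$ be an invertible measure preserving map of a standard probability space $(\Omega,m)$, and put
\begin{equation}
Tf=\sum_{x}p(x)\,f\circ\tau^{x},\qquad\text{so that}\qquad T^{n}f=\sum_{x}p_{n}(x)\,f\circ\tau^{x}. \label{T}
\end{equation}
We write $f^{\ast}=\sup_{n\geq1}|T^{n}f|$. The walk has \emph{bounded angular ratio} if
\begin{equation}
\sup_{0<|t|\leq\pi}\frac{|1-\phi(t)|}{1-|\phi(t)|}<\infty. \label{BAR}
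\end{equation}

\begin{theorem}
\label{ERG}For a walk in Feller's class the following are equivalent:

(a) $T^{n}f$ converges a.e. for every $(\Omega,m,\tau)$ and every $f\in L^{1}$;

(b) the angular ratio is bounded;

(c) the walk is centred.

\noindent When they hold, $m(f^{\ast}>\lambda)\leq C\lambda^{-1}\Vert f\Vert_{1}$ for all $\lambda>0$.
\end{theorem}

\begin{remark}
Suppose that $X$ is attracted to a stable law of index $\alpha$, so that (\ref{F}) holds. By Karamata's theorem, (c) is automatic if $\alpha<1$, and it means $\E X=0$ if $\alpha\in(1,2]$. If $\alpha=1$ it means $\E(X:|X|\leq r)=O(r\Prob(|X|>r))$.
\end{remark}

\begin{remark}
Convergence in the $L^{1}$ case was proved for symmetric unimodal $p$ in \cite{BJR}. For mean zero and finite variance it is due to Bellow and Calder\'{o}n \cite{BC}, following Reinhold \cite{Re}, who needed a higher moment. Classes with infinite variance were treated by Wedrychowicz \cite{W}, under smoothness conditions on $\phi$, and by Cuny \cite{Cu}, under monotonicity conditions on $p$. The method of \cite{BC} needs a pointwise bound on the differences of $p_{n}$, which can fail under (\ref{F}) and (\ref{C}). We use instead an integrated bound of the kind introduced by Z\'{o} \cite{Zo}.
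\end{remark}

To go beyond Feller's class we consider an arbitrary \emph{Markov operator} $T$ on $(\Omega,m)$. This is a positive linear map of $L^{1}$ with $T1=1$ and $\int Tf=\int f$. Its adjoint $T^{\ast}$ is again a Markov operator. We call $T$ \emph{analytic} if, for some $C_{0}\geq1$,
\begin{equation}
\Vert T^{n+1}-T^{n}\Vert_{L^{2}\rightarrow L^{2}}\leq C_{0}/n,\qquad n\geq1. \label{an}
\end{equation}
We say that $T$ has \emph{Rota's property} if there are a Markov operator $\Lambda$ and a constant $C_{1}$ with
\begin{equation}
T^{2n}f\leq C_{1}\Lambda T^{\ast n}T^{n}f\qquad\text{for all }n\geq1\text{ and }f\geq0. \label{rota}
\end{equation}
The square of a self-adjoint Markov operator has both properties, the first by the spectral theorem and the second with $\Lambda=I$. Put $\ell(s)=\log\log(e^{e}+s)$.

\begin{theorem}
\label{OP}(i) Let $T$ be an analytic Markov operator. For bounded $f$ and $\lambda>0$,
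\begin{equation}
m(f^{\ast}>\lambda)\leq\frac{C\Vert f\Vert_{1}}{\lambda}\,\ell\left(\frac{\Vert f\Vert_{\infty}}{\lambda}\right). \label{weak}
\end{equation}
Also $T^{n}f$ converges a.e. whenever $\int|f|\,\ell(|f|)^{\beta}<\infty$ for some $\beta>1$.

(ii) If in addition $T$ has Rota's property, then $T^{n}f$ converges a.e. whenever $\int|f|\,\ell(|f|)<\infty$.

(iii) Let $\psi\geq0$ be non-decreasing, with $\psi(s)=o(\ell(s))$ as $s\rightarrow\infty$. There are a self-adjoint Markov operator $R$ and an integrable $f\geq0$ such that $\int f\psi(f)<\infty$ and $\sup_{n}R^{2n}f=\infty$ a.e.
\end{theorem}

\begin{remark}
For self-adjoint $R$, the convergence of $R^{2n}f$ was proved by Stein \cite{St} in $L^{p}$, $p>1$, and by Rota \cite{R} in $L\log L$. Ornstein \cite{O} gave a counterexample in $L^{1}$. We know of no earlier result between these two classes; parts (ii) and (iii) place the threshold at $L\log\log L$. For analytic operators the $L^{p}$ theory is in \cite{LX}. The example in (iii) is a quantitative version of Ornstein's idea, as explained by Tao \cite{Tao}: mass is stored on small sets and released at chosen times.
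\end{remark}

\begin{remark}
The proof of Theorem \ref{OP} does not use Theorem \ref{LLD}. It shares with \cite{D} the plan of splitting a renewal sum into long lags, which are harmless, and short lags, which carry the anomaly. Its other ingredients are classical: the energy method of potential theory, the Kolmogorov--Seliverstov linearisation, Rademacher--Menshov splitting and Rota's martingale. We also recall, without having been able to consult it, a recent weak type bound of order $\log d$ for the heat semigroup of $\mathbb{R}^{d}$, due to Spector and Stockdale. The logarithm in (\ref{sparse}) below is of the same nature.
\end{remark}

\section{Proof of Theorem \ref{LLD}}

\begin{proof}
The function $Q$ is locally Lipschitz, with $Q^{\prime}(r)=-2K(r)/r$ a.e. By (\ref{F}) there are $\kappa\in(0,2]$ and $r_{0}\geq1$ with $\kappa Q\leq2K\leq2Q$ on $[r_{0},\infty)$. Hence
\begin{equation}
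(r/s)^{2}\leq Q(s)/Q(r)\leq(r/s)^{\kappa},\qquad r_{0}\leq r\leq s. \label{pot}
\end{equation}
So $a_{N}$ is well defined for large $N$, and
\begin{equation}
a_{2N}\geq\sqrt{2}\,a_{N},\qquad a_{N}\leq CN^{1/\kappa}. \label{grow}
\end{equation}
Fix a large $N$ and write $a=a_{N}$. Split $p=q+\bar{q}$, where $q(x)=p(x)\one_{(|x|\leq a)}$, and let $q_{k}$ and $\bar{q}_{k}$ be the $k$-fold convolutions of the two parts. We first show that
\begin{equation}
q_{k}(x)+a|\nabla q_{k}(x)|\leq Ce^{-|x|/a}\times\left\{
\begin{array}{ll}
a^{-1}, & N/2\leq k\leq2N,\\
a, & 0\leq k\leq2N.
\end{array}\right. \label{trunc}
\end{equation}

As in \cite{D}, we tilt the truncated law. Take $\mu=\pm1/a$, with the sign of $x$, and put
\[
\tilde{\phi}(t)=\sum_{z}q(z)e^{(\mu+it)z},\qquad m_{0}=\tilde{\phi}(0).
\]
Since $e^{u}\leq1+u+u^{2}$ for $|u|\leq1$, condition (\ref{C}) gives
\[
m_{0}\leq1+|M(a)|+K(a)\leq1+C/N.
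\]
Thus $q_{k}(x)\leq m_{0}^{k}e^{-|x|/a}\leq Ce^{-|x|/a}$ for $k\leq2N$, and the second case of (\ref{trunc}) follows.

For the first case, note that $|\tilde{\phi}(t)|^{2}\leq m_{0}^{2}-e^{-2}D(t)$, where
\[
D(t)=\sum_{z,z^{\prime}}q(z)q(z^{\prime})\{1-\cos t(z-z^{\prime})\}.
\]
Let $r=1/|t|\leq a$. Keep only the terms with $|z|,|z^{\prime}|\leq r$, and use $1-\cos u\geq u^{2}/3$ for $|u|\leq2$. This gives
\[
D(t)\geq\tfrac{2}{3}\left\{(1-G(r))K(r)-M(r)^{2}\right\}.
\]
By (\ref{F}), (\ref{C}) and the fact that $Q(r)\rightarrow0$, the right side is at least $cQ(r)$ once $r$ exceeds some constant $r_{1}$. On $1/r_{1}\leq|t|\leq\pi$ we have $D(t)\rightarrow1-|\phi(t)|^{2}$ uniformly as $N\rightarrow\infty$, so $D(t)\geq c$ there. Using (\ref{pot}) we conclude that
\[
D(t)\geq cQ(1/|t|)\geq c(a|t|)^{\kappa}/N,\qquad1/a\leq|t|\leq\pi.
\]
Together with $|\tilde{\phi}|\leq m_{0}$, this shows that
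\[
|\tilde{\phi}(t)|^{k}\leq C\exp\{-c(a|t|)^{\kappa}\},\qquad|t|\leq\pi,\quad N/2\leq k\leq2N.
\]
By Fourier inversion,
\begin{align*}
e^{\mu x}q_{k}(x)&=\frac{1}{2\pi}\int_{-\pi}^{\pi}e^{-itx}\tilde{\phi}(t)^{k}dt,\\
e^{\mu x}\nabla q_{k}(x)&=\frac{1}{2\pi}\int_{-\pi}^{\pi}e^{-itx}(e^{-\mu-it}-1)\tilde{\phi}(t)^{k}dt.
\end{align*}
As $|e^{-\mu-it}-1|\leq C(a^{-1}+|t|)$, these are $O(a^{-1})$ and $O(a^{-2})$ respectively. This proves (\ref{trunc}).

We now restore the large steps. For $N\leq n\leq2N$,
\[
p_{n}=\sum_{j=0}^{n}\binom{n}{j}\bar{q}_{j}\ast q_{n-j},\qquad\binom{n}{j}\leq\frac{(2N)^{j}}{j!}.
\]
If $j\leq N/2$ we apply the first case of (\ref{trunc}) to $q_{n-j}$. If $j>N/2$ we apply the second, observing that then $a^{2}\leq C2^{j}$ by (\ref{grow}). It follows that
\[
p_{n}(x)+a|\nabla p_{n}(x)|\leq\frac{C}{a}\sum_{z}\sum_{j\geq0}\frac{(4N)^{j}}{j!}\bar{q}_{j}(z)e^{-|x-z|/a}.
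\]
The L\'{e}vy measure of $Z_{N}$ has mass $4NG(a)\leq4$. So the right side is at most $Ch_{N}(x)$, which is (\ref{l1}).

Finally, let $\xi$ be independent of $Z_{N}$, with mass function proportional to $e^{-|x|/a}$. Then $h_{N}(x)\leq3\Prob(Z_{N}+\xi=x)$, which gives the first part of (\ref{l2}). For $R\geq a$, (\ref{pot}) yields
\[
\Prob(|\xi|>R/2)\leq Ca^{2}/R^{2}\leq CNQ(R).
\]
If $Z_{N}$ has the jumps $Y_{1},\ldots,Y_{\nu}$, then
\begin{align*}
\Prob(|Z_{N}|>R/2)&\leq4\,\E\Big(\nu\sum_{i\leq\nu}\min(1,Y_{i}^{2}/R^{2})\Big)\\
&\leq4(1+\E\nu)\cdot4NQ(R)\leq80NQ(R).
\end{align*}
The second part of (\ref{l2}) follows.
\end{proof}

\section{Proof of Theorem \ref{ERG}}

\begin{proof}
Losert \cite{Los} proved that if a strictly aperiodic walk has unbounded angular ratio, then $T^{n}f$ fails to converge a.e. for some system and some indicator function $f$. So (a) implies (b). Next,
\[
|\mathrm{Im}\,\phi(1/r)-M(r)|\leq Q(r),\qquad1-|\phi(1/r)|\leq1-\mathrm{Re}\,\phi(1/r)\leq2Q(r),
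\]
so (b) implies (c).

Assume (c). We first prove that, for non-negative $f\in\ell^{1}(\Z)$,
\begin{equation}
\#\{x:\sup_{n}p_{n}\ast f(x)>3\lambda\}\leq C\lambda^{-1}\Vert f\Vert_{1}. \label{onZ}
\end{equation}
Use the Calder\'{o}n--Zygmund decomposition over the maximal dyadic intervals $I$ on which the mean of $f$ exceeds $\lambda$. It gives $f=g+\sum_{I}b_{I}$, where $0\leq g\leq2\lambda$, each $b_{I}$ is supported by $I$ and has sum zero, and
\[
\sum_{I}\Vert b_{I}\Vert_{1}\leq2\Vert f\Vert_{1},\qquad\sum_{I}|I|\leq\Vert f\Vert_{1}/\lambda.
\]
Let $I^{\ast}$ be the set of points within distance $|I|$ of $I$. Since $p_{n}\ast g\leq2\lambda$, (\ref{onZ}) will follow from Chebyshev's inequality once we know that
\begin{equation}
\sum_{x\notin I^{\ast}}\sup_{n}|p_{n}\ast b_{I}(x)|\leq C\Vert b_{I}\Vert_{1}. \label{horm}
\end{equation}

Each fixed $n$ contributes at most $\Vert b_{I}\Vert_{1}$ to (\ref{horm}). It is therefore enough to consider the blocks $N\leq n\leq2N$, where $N\geq N_{0}$ is a power of $2$.

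Suppose that $a_{N}\geq|I|$. Since $b_{I}$ has sum zero, we may replace $p_{n}(x-y)$ in the convolution by $p_{n}(x-y)-p_{n}(x-y_{0})$, with $y_{0}\in I$ fixed. By the bound on $\nabla p_{n}$ in (\ref{l1}) and the first part of (\ref{l2}), the block contributes at most $C\Vert b_{I}\Vert_{1}|I|/a_{N}$. By (\ref{grow}) these contributions add up to at most $C\Vert b_{I}\Vert_{1}$.

Suppose that $a_{N}<|I|$, so that $NQ(|I|)<1$. We have $|x-y|>|I|$ for $x\notin I^{\ast}$ and $y\in I$. By the bound on $p_{n}$ and the second part of (\ref{l2}), the block contributes at most $C\Vert b_{I}\Vert_{1}NQ(|I|)$. These terms also form a geometric series with sum at most $C\Vert b_{I}\Vert_{1}$. This proves (\ref{horm}), and so (\ref{onZ}).

The same inequality holds for the reflected walk. Calder\'{o}n's principle \cite{Cal} transfers weak type inequalities for convolutions on $\Z$ to every measure preserving system, and so $m(f^{\ast}>\lambda)\leq C\lambda^{-1}\Vert f\Vert_{1}$. Consequently the set of $f$ for which $T^{n}f$ converges a.e. is closed in $L^{1}$. It contains the $\tau$-invariant functions. It also contains $g-g\circ\tau$ for bounded $g$, because $\sum_{x}|\nabla p_{n}(x)|\leq C/a_{n}\rightarrow0$. These functions span a dense subspace, and (a) follows.
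\end{proof}

\section{Proof of Theorem \ref{OP}}

\begin{proof}
Le Merdy and Xu \cite{LX} showed that a positive contraction of $L^{2}$ which obeys (\ref{an}) satisfies
\begin{equation}
\Big\Vert\sup_{n\geq0}|T^{n}f|\Big\Vert_{2}\leq C\Vert f\Vert_{2},\qquad\sum_{n\geq1}n\Vert T^{n}(T-I)f\Vert_{2}^{2}\leq C\Vert f\Vert_{2}^{2}. \label{lx}
\end{equation}
This applies to both $T$ and $T^{\ast}$. It implies that $T^{n}f$ converges a.e. for $f\in L^{2}$, since that is clear for fixed points of $T$ and for $f\in(T-I)L^{2}$. By duality, for disjoint sets $B_{j}$ and any integers $e_{j}\geq0$,
\begin{equation}
\Big\Vert\sum_{j}T^{e_{j}}\one_{B_{j}}\Big\Vert_{2}+\Big\Vert\sum_{j}T^{\ast e_{j}}\one_{B_{j}}\Big\Vert_{2}\leq Cm\Big(\bigcup_{j}B_{j}\Big)^{1/2}. \label{dual}
\end{equation}
From now on $f\geq0$, and $N$ always denotes a power of $2$. For $L=2^{d}$ let
\[
\cN_{L}=\Big\{N+\frac{iN}{\min(L,N)}:\ N=1,2,4,\ldots,\quad0\leq i<\min(L,N)\Big\}.
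\]
This set has at most $L$ points in each block $[N,2N)$.

\medskip
\emph{Step 1: a renewal sum.} We show that
\begin{equation}
m\Big(\sup_{n\in\cN_{L}}T^{n}f>\lambda\Big)\leq C(1+d)\lambda^{-1}\Vert f\Vert_{1}. \label{sparse}
\end{equation}
Take $\lambda=1$. Let $B_{n}$ be disjoint sets with $T^{n}f>1$ on $B_{n}$, all empty except for finitely many $n\in\cN_{L}$, and let $B$ be their union. We have to bound $m(B)$. Put
\[
v_{n}=\sum_{j\leq n}T^{n-j}\one_{B_{j}},\qquad\mathcal{E}=\sum_{n}\int_{B_{n}}v_{n}=\sum_{j\leq n}\langle T^{n-j}\one_{B_{j}},\one_{B_{n}}\rangle.
\]
We claim that
\begin{equation}
\mathcal{E}\leq C(1+d)\,m(B). \label{energy}
\end{equation}

The terms with $j=n$ add up to $m(B)$. For a set of times $J$ write $b(J)=\sum_{j\in J}m(B_{j})$. If $\max J\leq s\leq\min J^{\prime}$, then (\ref{dual}) gives
\begin{align*}
\sum_{j\in J,\,n\in J^{\prime}}\langle T^{n-j}\one_{B_{j}},\one_{B_{n}}\rangle&=\Big\langle\sum_{j\in J}T^{s-j}\one_{B_{j}},\sum_{n\in J^{\prime}}T^{\ast(n-s)}\one_{B_{n}}\Big\rangle\\
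&\leq C\{b(J)+b(J^{\prime})\}.
\end{align*}
Bisect the points of $\cN_{L}$ in each block, then bisect the halves, and so on. There are at most $d$ generations, and each pair $j<n$ in a block is separated exactly once. So pairs in a common block contribute at most $Cd\,m(B)$.

For pairs in different blocks let $I_{k}=[2^{k},2^{k+1})$ and
\[
g_{k}=\sum_{j\in I_{k}}T^{2^{k+1}-j}\one_{B_{j}},\qquad g_{l}^{\prime}=\sum_{n\in I_{l}}T^{\ast(n-2^{l})}\one_{B_{n}}.
\]
These pairs contribute $\sum_{k<l}\langle T^{2^{l}-2^{k+1}}g_{k},g_{l}^{\prime}\rangle$. By (\ref{an}), the operators $T^{2^{l}-2^{k+1}}$ and $T^{2^{l}}$ differ in norm by at most $4C_{0}2^{k-l}$. By positivity and (\ref{dual}), the contribution is therefore at most
\[
\Big\langle\sum_{k}g_{k},\sum_{l}T^{\ast2^{l}}g_{l}^{\prime}\Big\rangle+C\sum_{k<l}2^{k-l}b(I_{k})^{1/2}b(I_{l})^{1/2}\leq Cm(B).
\]
This proves (\ref{energy}).

Let $\theta$ be twice the coefficient of $m(B)$ in (\ref{energy}), and put $B_{n}^{\prime}=B_{n}\cap\{v_{n}\leq\theta\}$. By Chebyshev's inequality $\sum_{n}m(B_{n}^{\prime})\geq m(B)/2$. Define $v_{n}^{\prime}$ like $v_{n}$, but using the sets $B_{j}^{\prime}$, so that
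\[
v_{0}^{\prime}=0,\qquad v_{n}^{\prime}=Tv_{n-1}^{\prime}+\one_{B_{n}^{\prime}}.
\]
By induction, $v_{n}^{\prime}\leq\theta T^{n}f$. Indeed, on $B_{n}^{\prime}$ we have $v_{n}^{\prime}\leq v_{n}\leq\theta\leq\theta T^{n}f$, and elsewhere $v_{n}^{\prime}=Tv_{n-1}^{\prime}$. Integrating this for large $n$ gives $m(B)/2\leq\theta\Vert f\Vert_{1}$, and (\ref{sparse}) follows.

\medskip
\emph{Step 2: sampling.} We show that for bounded $f$ there are $L=2^{d}$ and a function $W\geq0$ with
\begin{equation}
f^{\ast}\leq2\sup_{n\in\cN_{L}}T^{n}f+3W,\qquad\Vert W\Vert_{2}^{2}\leq C\Vert f\Vert_{1},\qquad1\leq d\leq C\ell(\Vert f\Vert_{\infty}). \label{sample}
\end{equation}
Let $A$ and $D$ be the smallest powers of $2$ with $A\geq2e^{2}C_{0}$ and $D\geq\log(e^{e}+\Vert f\Vert_{\infty})$, and take $L=2AD^{2}$. All positive integers less than $L$ belong to $\cN_{L}$, so we need only consider blocks with $N\geq L$.

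Fix a point of $\Omega$, and write $u(n)$ for the value of $T^{n}f$ there. Put
\[
W_{N}=\frac{(N/A)^{D}}{D!}\max_{N\leq n\leq2N}|T^{n}(T-I)^{D}f|.
\]
Divide $[N,2N]$ into $A$ intervals of length $N/A$. On each of them, Newton's forward difference formula gives a polynomial $\pi$ of degree less than $D$ with $|u-\pi|\leq W_{N}$ at all the integer points. By Markov's inequality for polynomials,
\[
\max|\pi^{\prime}|\leq\frac{2AD^{2}}{N}\max|\pi|=\frac{L}{N}\max|\pi|,
\]
the maxima being over the real interval. Every point of that interval is within $N/2L$ of a point of $\cN_{L}$ in it. Hence $\max|\pi|$ is at most twice the maximum of $|\pi|$ over those points. This gives the first part of (\ref{sample}), with $W=\sup_{N\geq L}W_{N}$.

Let $s_{N}=\Vert T^{N/2}(T-I)f\Vert_{2}$. Applying (\ref{an}) to each factor $T^{N/2D}(T-I)$, we find that
\[
\Vert T^{n}(T-I)^{i+1}f\Vert_{2}\leq(2C_{0}D/N)^{i}s_{N},\qquad n\geq N,\quad0\leq i\leq D.
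\]
The maximum in $W_{N}$ is bounded by
\[
|T^{N}(T-I)^{D}f|+\sum_{n=N}^{2N-1}|T^{n}(T-I)^{D+1}f|.
\]
Since $D!\geq(D/e)^{D}$, it follows that
\[
\Vert W_{N}\Vert_{2}\leq2Ns_{N}(2eC_{0}/A)^{D}\leq2e^{-D}Ns_{N}.
\]
The norms $\Vert T^{n}(T-I)f\Vert_{2}$ decrease with $n$, so (\ref{lx}) gives $\sum_{N}N^{2}s_{N}^{2}\leq C\Vert f\Vert_{2}^{2}$. Therefore
\[
\Vert W\Vert_{2}^{2}\leq Ce^{-2D}\Vert f\Vert_{\infty}\Vert f\Vert_{1}\leq C\Vert f\Vert_{1},
\]
and (\ref{sample}) is proved.

\medskip
\emph{Step 3: proof of (i).} By (\ref{sparse}) and (\ref{sample}) we have $m(f^{\ast}>5)\leq C\Vert f\Vert_{1}\ell(\Vert f\Vert_{\infty})$, and (\ref{weak}) follows by scaling. For unbounded $f$ write
\begin{equation}
f=\sum_{k\geq0}f_{k},\qquad f_{k}=f\one_{(2^{k}\leq\ell(f)<2^{k+1})}. \label{pieces}
\end{equation}
Each $f_{k}$ is bounded, so $T^{n}f_{k}$ converges a.e. By dominated convergence, $T^{n}f$ converges a.e. provided that $\sum_{k}f_{k}^{\ast}<\infty$ a.e. For $k\geq1$, (\ref{weak}) gives
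\[
m(f_{k}^{\ast}>k^{-2})\leq Ck^{2}2^{k}\Vert f_{k}\Vert_{1}.
\]
This is summable when $\sum_{k}2^{\beta k}\Vert f_{k}\Vert_{1}<\infty$ with $\beta>1$, and the Borel--Cantelli lemma completes the proof of (i).

\medskip
\emph{Step 4: a local form of Rota's inequality.} Assume (\ref{rota}). Fix $\eta>0$ and put
\[
\Phi(u)=(u+\eta)\log(1+u/\eta),\qquad H(F)=\int\Phi(F).
\]
Note that $H(TF)\leq H(F)$, by convexity. We show that for bounded $F\geq0$ and $t\geq1$
\begin{equation}
\int\Big(\max_{0\leq n\leq t}T^{n}F-C_{1}\eta\Big)_{+}\leq C\left\{\Vert F\Vert_{1}+H(F)-H(T^{t}F)\right\}, \label{local}
\end{equation}
where $C$ does not depend on $\eta$.

Let $\omega_{0},\ldots,\omega_{t}$ be the stationary Markov chain with transition operator $T^{\ast}$, and put $Y_{n}=T^{n}F(\omega_{n})$. Then $Y_{t},Y_{t-1},\ldots,Y_{0}$ is a martingale, and $\E(Y_{n}\mid\omega_{0})=T^{\ast n}T^{n}F(\omega_{0})$. Write $\bar{Y}=\max_{n}Y_{n}$, $V_{0}=Y_{0}+\eta$ and $V_{t}=Y_{t}+\eta$. Apply Doob's maximal inequality conditionally on $\omega_{t}$, and integrate over the levels above $V_{t}$. This gives
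\[
\E(\bar{Y}-V_{t})_{+}\leq\E\left\{Y_{0}\log^{+}(\bar{Y}/V_{t})\right\}.
\]
The elementary inequality $x\log^{+}(y/z)\leq\frac{1}{2}(y-z)_{+}+x\log^{+}(2x/z)$ then yields
\[
\E(\bar{Y}-V_{t})_{+}\leq2\,\E\left\{Y_{0}\log^{+}(2Y_{0}/V_{t})\right\}.
\]
The variable $\Delta=V_{0}\log(V_{0}/V_{t})-V_{0}+V_{t}$ is non-negative, and its mean is $H(F)-H(T^{t}F)$. Treating the cases $V_{0}\leq e^{2}V_{t}$ and $V_{0}>e^{2}V_{t}$ separately, we see that $Y_{0}\log^{+}(2Y_{0}/V_{t})\leq3Y_{0}+2\Delta$. So by Jensen's inequality
\[
\int\Big(\max_{n\leq t}T^{\ast n}T^{n}F-\eta\Big)_{+}\leq\E(\bar{Y}-\eta)_{+}\leq7\Vert F\Vert_{1}+4\{H(F)-H(T^{t}F)\}.
\]
Since $(\Lambda g-\eta)_{+}\leq\Lambda(g-\eta)_{+}$, this and (\ref{rota}) deal with the even $n\geq2$ in (\ref{local}). For the odd $n\geq3$, replace $F$ by $TF$ and $t$ by $t-1$. The terms $n=0$ and $n=1$ contribute at most $2\Vert F\Vert_{1}$. Thus (\ref{local}) holds.

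\medskip
\emph{Step 5: proof of (ii).} Let $f$ be bounded, with $\delta=\Vert f\Vert_{1}\in(0,1]$. We show that
\begin{equation}
\int\min(f^{\ast},1)\leq C\left\{\delta^{1/2}+\delta\,\ell(\Vert f\Vert_{\infty})\right\}. \label{strong}
\end{equation}
Take $L=2^{d}$ from Step 2, and put $w_{n}=\min(T^{n}f,1)$. Then $Tw_{n}\leq w_{n+1}$. So the numbers $\delta_{N}=\int w_{2N}-\int w_{N}$ are non-negative, and their sum is at most $\delta$. For an interval $I=(s,t]$ put
\[
F_{I}=w_{t}-T^{t-s}w_{s},
\]
so that $0\leq F_{I}\leq1$ and $\Vert F_{I}\Vert_{1}=\int w_{t}-\int w_{s}$.

Bisect $(N,2N]$ repeatedly, down to intervals of length $N/\min(L,N)$. If $I$ and $I^{\prime}$ are the left and right halves of $I^{\prime\prime}$, then
\begin{equation}
F_{I^{\prime\prime}}=T^{|I|}F_{I}+F_{I^{\prime}}. \label{merge}
\end{equation}
For $n\in\cN_{L}\cap[N,2N)$, the interval $(N,n]$ is a disjoint union of at most $d$ left halves $I=(s,t]$, each with $0\leq n-t<|I|$. Telescoping, we get $w_{n}=T^{n-N}w_{N}+\sum T^{n-t}F_{I}$. With $g=\sup_{N}w_{N}$ it follows that
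\begin{equation}
\sup_{n\in\cN_{L}}w_{n}\leq\sup_{j\geq0}T^{j}g+C_{1}d\eta+\sum_{I}\Big(\max_{0\leq j\leq|I|}T^{j}F_{I}-C_{1}\eta\Big)_{+}, \label{three}
\end{equation}
where the sum is over all the left halves in all the blocks.

By (\ref{sparse}) with $L=1$,
\[
\Vert g\Vert_{2}^{2}=\int_{0}^{1}2\lambda\,m(g>\lambda)\,d\lambda\leq C\delta.
\]
So by (\ref{lx}) the first term in (\ref{three}) has integral at most $C\delta^{1/2}$.

To the last term we apply (\ref{local}). In the block $(N,2N]$ the norms $\Vert F_{I}\Vert_{1}$ add up to at most $d\delta_{N}$. To sum the entropy differences, observe that
\[
\Phi(x+y)-\Phi(x)-\Phi(y)=\int_{0}^{x}\!\!\int_{0}^{y}\frac{du\,dv}{\eta+u+v}\leq2\sqrt{xy}\leq x+y.
\]
By (\ref{merge}), therefore,
\[
H(F_{I})-H(T^{|I|}F_{I})\leq H(F_{I})+H(F_{I^{\prime}})-H(F_{I^{\prime\prime}})+\Vert F_{I^{\prime\prime}}\Vert_{1}.
\]
When these are summed over a block, the only positive values of $H$ that survive are those for the shortest intervals. Since $\Phi(u)\leq u\{1+\log(1+1/\eta)\}$ on $[0,1]$, the sum is at most $\{d+1+\log(1+1/\eta)\}\delta_{N}$. We now sum over $N$ and choose $\eta=\delta^{1/2}/d$, obtaining
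\[
\int\sup_{n\in\cN_{L}}w_{n}\leq C\delta^{1/2}+C\{d+\log(1/\delta)\}\delta\leq C(\delta^{1/2}+d\delta).
\]
Together with (\ref{sample}) this gives (\ref{strong}).

If $\int f\ell(f)<\infty$, the pieces in (\ref{pieces}) satisfy $\sum_{k}2^{k}\Vert f_{k}\Vert_{1}<\infty$, and hence also $\sum_{k}\Vert f_{k}\Vert_{1}^{1/2}<\infty$. By (\ref{strong}), $\sum_{k}\int\min(f_{k}^{\ast},1)<\infty$. So $\sum_{k}f_{k}^{\ast}<\infty$ a.e., and (ii) follows as in Step 3.

\medskip
\emph{Step 6: proof of (iii).} Let $S$ be the walk with $p(x)$ proportional to $(1+x^{2})^{-1}$. It is attracted to the Cauchy law, and Gnedenko's local limit theorem gives $p_{2j}(j)\geq c/j$ for all $j\geq1$.

For large $N$ put $\varepsilon=1/(4N)$ and $\rho=\varepsilon/(1-\varepsilon)$. Define a Markov chain $R_{N}$ on $(\Z/N\Z)\times\{0,1,\ldots,2N\}$ as follows. With probability $\varepsilon$ it moves from $(v,i)$ to $(v,i+1)$, staying where it is if $i=2N$. With probability $1-\varepsilon$ it moves to $(v,i-1)$ if $i\geq1$, and to $(v+X,0)$ if $i=0$. This chain is reversible for the probability measure $m_{N}(v,i)\propto\rho^{i}$, and $m_{N}(i\geq1)\leq\rho$.

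Let $F_{N}(v,2v)=\rho^{-2v}$ for $v=1,\ldots,N$, and let $F_{N}$ vanish elsewhere. Then
\[
\Vert F_{N}\Vert_{1}\leq1,\qquad m_{N}(F_{N}\neq0)\leq1/N,\qquad\Vert F_{N}\Vert_{\infty}\leq\Gamma_{N}:=(4N)^{2N}.
\]
With probability at least $1/2$, the first $2N$ steps of the chain all take the second alternative. So by reversibility
\[
R_{N}^{2v}F_{N}(v,0)=\sum_{w=1}^{N}R_{N}^{2v}\big((w,2w),(v,0)\big)\geq\frac{1}{2}\sum_{w<v}p_{2(v-w)}(v-w)\geq c\log v.
\]
Thus $\sup_{n}R_{N}^{2n}F_{N}\geq c\log N$ on a set of measure at least $1/3$.

Since $\ell(2\Gamma_{N})\leq C\log N$, we can choose $N_{j}$ increasing so fast that $\log N_{j}\geq j2^{j}$, that $\sum_{i\leq j}\Gamma_{N_{i}}\leq2\Gamma_{N_{j}}$, and that
\[
\sum_{j}(j+1)\psi(2\Gamma_{N_{j}})/\log N_{j}<\infty.
\]
Let $R$ be the product of the chains $R_{N_{j}}$, which is a self-adjoint Markov operator on the product space. Put $f=\sum_{j}g_{j}$, where $g_{j}=jF_{N_{j}}/\log N_{j}$ is regarded as a function of the $j$-th coordinate. Then $\Vert f\Vert_{1}\leq1$. The events $\{\sup_{n}R^{2n}g_{j}\geq cj\}$ are independent and have probability at least $1/3$, so $\sup_{n}R^{2n}f=\infty$ a.e.

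Almost surely only finitely many $g_{j}$ are non-zero. If the last of them has index $j$, then $f\leq2\Gamma_{N_{j}}$. By independence,
\[
\int f\psi(f)\leq\sum_{j}\psi(2\Gamma_{N_{j}})\left\{\Vert g_{j}\Vert_{1}+m(g_{j}\neq0)\Vert f\Vert_{1}\right\}<\infty,
\]
and (iii) is proved.
\end{proof}

\section{Arbitrary random walks}

We return to the operator (\ref{T}), but no longer assume (\ref{F}).

\begin{theorem}
\label{ALL}For every strictly aperiodic walk with bounded angular ratio, $T^{n}f$ converges a.e. whenever $\int|f|\,\ell(|f|)^{\beta}<\infty$ for some $\beta>1$. For symmetric walks, $\beta=1$ is allowed.
\end{theorem}

\begin{proof}
By (\ref{BAR}),
\[
|\phi^{n}(1-\phi)|\leq C|\phi|^{n}(1-|\phi|)\leq C/n.
\]
So $T$ is analytic, by the spectral theorem for the unitary operator $f\mapsto f\circ\tau$. If the walk is symmetric then $T=T^{\ast}$, and (\ref{rota}) holds. Now apply Theorem \ref{OP}.
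\end{proof}

\medskip
The operator in Theorem \ref{OP}(iii) is not of the form (\ref{T}), so that example does not rule out the following answer to the question of \cite{BJR}. We have proved it only in Feller's class.

\begin{conjecture}
Theorem \ref{ALL} holds with $\beta=0$.
\end{conjecture}

\section{Free groups}

Let the free group on $r\geq2$ generators act by measure preserving maps on $(\Omega,m)$. Write $\sigma_{n}f(\omega)$ for the average of $f(\gamma\omega)$ over the reduced words $\gamma$ of length $n$. Nevo and Stein \cite{NS} proved that $\sigma_{2n}f$ converges a.e. for $f\in L^{p}$, $p>1$. Bufetov \cite{Bu} extended this to $L\log L$, and Tao \cite{Tao} showed that it can fail in $L^{1}$.

\begin{theorem}
If $\int|f|\,\ell(|f|)<\infty$, then $\sigma_{2n}f$ converges a.e.
\end{theorem}

\begin{proof}
We use the non-backtracking operator of \cite{Bu}. Let $\Sigma$ consist of the generators and their inverses, with the uniform measure, and put $q=2r-1$. On $\Omega\times\Sigma$ let $\Pi$ be averaging over $\Sigma$, and define
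\[
Jg(\omega,s)=g(s\omega,s^{-1}),\qquad Ug(\omega,s)=\frac{1}{q}\sum_{s^{\prime}\neq s}g(\omega,s^{\prime}),\qquad V=JU.
\]
Then $J$ and $U$ are self-adjoint Markov operators, $J^{2}=I$, and $U=\Pi-q^{-1}(I-\Pi)$. If $f$ is regarded as a function on $\Omega\times\Sigma$, then $\sigma_{n}f=\Pi V^{n}f$. It is therefore enough to check that $T=V^{2}$ satisfies the hypotheses of Theorem \ref{OP}(ii).

Since $V^{\ast}V=U^{2}=(1-q^{-1})U+q^{-1}I$, we have on non-negative functions
\[
V^{\ast k}V^{k}\geq(1-q^{-1})(UJ)^{k-1}U(JU)^{k-1}=(1-q^{-1})JV^{2k-1}.
\]
Taking $k=2n$ gives (\ref{rota}), with $\Lambda=VJ$. This step is Bufetov's.

For analyticity we bound the numerical range, as Delyon and Delyon \cite{DD} did for products of projections. Write $T=U^{\prime}U$ with $U^{\prime}=JUJ$. Let $\Vert g\Vert_{2}=1$, and put
\[
z=\langle Tg,g\rangle=\langle Ug,U^{\prime}g\rangle,\qquad y=\Vert(I-\Pi)g\Vert_{2}^{2}+\Vert(I-\Pi)Jg\Vert_{2}^{2}.
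\]
Then
\[
|z|\leq\tfrac{1}{2}\left(\Vert Ug\Vert_{2}^{2}+\Vert U^{\prime}g\Vert_{2}^{2}\right)=1-\tfrac{1}{2}(1-q^{-2})y.
\]
The identity $I-T=(I-U)+(I-U^{\prime})-(I-U^{\prime})(I-U)$ gives $|1-z|\leq3y$. As $q\geq3$, it follows that $|1-z|\leq7(1-|z|)$. Hence $|z^{n}(1-z)|\leq7/n$ on the numerical range of $T$. By Crouzeix's theorem \cite{Cr}, the norm of a polynomial in a Hilbert space operator is at most $12$ times the supremum of its modulus on the numerical range. So (\ref{an}) holds.
\end{proof}

\end{document}
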